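\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bft}{\mathbf{t}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fL}{\mathfrak{L}}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\tr}{tr}

\begin{document}

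\title[Stochastic stability of Lyapunov exponents]
{On stochastic stability of Lyapunov exponents under additive noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Lyapunov exponents of a conservative system are known to be stable under
small random perturbations which spread out tangent directions. Additive noise
moves only the base point, and need not do so. We show that the exponents of
every $C^2$ area-preserving diffeomorphism of the two-torus are nevertheless
stable under additive noise, with no assumption of ergodicity or hyperbolicity.
In any dimension, all smooth linear cocycles over a volume-preserving
diffeomorphism of the torus have stable exponents if and only if every iterate
of the diffeomorphism is ergodic.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the effect of small additive noise on the Lyapunov exponents
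of a conservative system. Let $\T^d=\R^d/\Z^d$, and let $f\colon\T^d\to\T^d$ be a
$C^1$ diffeomorphism which preserves the Haar measure $\Leb$. We call $f$
\emph{totally ergodic} if $f^p$ is ergodic for every $p\ge1$. By a \emph{cocycle}
we mean a $C^1$ map $A\colon \T^d\to GL(k,\R)$, and we put
$$A^n(x)=A(f^{n-1}x)\cdots A(fx)A(x).$$
The Lyapunov exponents $\lambda_1(x)\ge\dots\ge\lambda_k(x)$ of these products
exist almost everywhere. Their integrals with respect to $\Leb$ are denoted by
$\lambda_1^0\ge\dots\ge\lambda_k^0$.

The basic example is $A=Df$, where $f$ is $C^2$, for instance the standard map
$$f(x,y)=(2x-y+a\sin 2\pi x,\;x).$$
Quasi-periodic cocycles, for which $f$ is an ergodic translation, are another.
In the absence of uniform hyperbolicity the exponents are hard to estimate, and
they can be fragile. A $C^1$ generic area-preserving surface diffeomorphism is
either Anosov or has zero exponents \cite{Bo}.

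We now add noise. Fix an absolutely continuous probability measure $\theta$ on
$\R^d$ with finite first moment, such as the uniform distribution on a cube or a
Gaussian. It need not be centred. Let $\PP=\Leb\times\theta^\N$. For $\eps>0$,
$x\in\T^d$ and $\bft=(t_0,t_1,\dots)$, define
$$x_0=x,\qquad y_n=x_n+\eps t_n,\qquad x_{n+1}=f(y_n).$$
Under $\PP$, the points $y_n$ form the stationary Markov chain
$y_{n+1}=f(y_n)+\eps t_{n+1}$. Write
$$A_\eps^n(x,\bft)=A(y_{n-1})\cdots A(y_1)A(y_0).$$
When $A=Df$, this is the derivative of the random map $x\mapsto x_n$. The
exponents $\lambda_1^\eps\ge\dots\ge\lambda_k^\eps$ of these random products are
almost surely constant (Lemma~\ref{lem:basic}). We say that $A$ has
\emph{stochastically stable exponents} if $\lambda_i^\eps\to\lambda_i^0$ as
$\eps\to0$, for every $i$.

We shall prove the following.

\begin{mainthm}
Let $f$ and $\theta$ be as above.
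\begin{enumerate}
\item If $d=2$ and $f$ is $C^2$, then $Df$ has stochastically stable exponents.
\item If $f$ is totally ergodic, then every $C^\infty$ cocycle has
stochastically stable exponents. In particular, $Df$ does if $f$ is $C^\infty$.
\item If $f$ is not totally ergodic, then there is a $C^\infty$ cocycle with
$\lambda_1^0>0$ and $\lambda_1^\eps=0$ for every $\eps>0$.
\item For any $f$, if $A$ is real analytic and the matrices $A(x)^{-1}A(y)$,
$x,y\in\T^d$, have no common invariant subspace other than $0$ and $\R^k$, then
$\lambda_1^\eps\to\lambda_1^0$.
\end{enumerate}
\end{mainthm}

The first statement has a counterpart for flows with molecular diffusion.

\begin{theorem}\label{thm:flow}
Let $u(t,x)$ be a $C^\infty$ divergence-free vector field on $\T^2$, of period
one in $t$, and let $f$ be its time-one map. As $\eps\to0$, the Lyapunov
exponents of the stochastic flow
$$dX_t=u(t,X_t)\,dt+\eps\,dW_t$$
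converge to the integrated exponents of $Df$.
\end{theorem}

\begin{rema}\label{rem:intro}
By Pesin's formula \cite{Pe}, statement (1) says that
$\lim_{\eps\to0}\lambda_1^\eps$ exists and equals the metric entropy of $f$.
This applies to the standard map at every parameter, whatever the structure of
its elliptic islands. Statement (2) covers every mixing diffeomorphism and every
ergodic translation, with no arithmetic condition. Statement (1) is false for
$d\ge4$, see Remark~\ref{rem:four}. We do not decide whether it holds for
$d=3$, and we obtain no rate of convergence.
\end{rema}

The closest earlier result is due to Ledrappier and Young \cite{LY91}, following
Young \cite{Yo}. They prove stability of the exponents, in particular for
volume-preserving diffeomorphisms, under a regularity condition on the
perturbation. Roughly speaking, the noise must randomize the matrices
themselves, with densities bounded by a power of $1/\eps$. Additive noise fails
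this condition, because the matrix is a function of the position. For special
maps a density on the projective bundle can be recovered after several steps.
Blumenthal, Xue and Young \cite{BXY} do this for maps of standard type, and
obtain lower bounds for $\lambda_1^\eps$ when the nonlinearity is large and
$\eps$ is not too small. In general there is no such density after any number
of steps, as products and skew products show. To our knowledge the additive case
has remained open, even for smooth area-preserving maps of $\T^2$.

Stability of exponents has been studied since the work of Kifer \cite{Ki}, who
showed that it can fail for independent matrices, and of Furstenberg and Kifer
\cite{FK}. For noise added directly to the matrices see \cite{FGQ}, and for
quasi-periodic cocycles with noise see \cite{CDK}. The book \cite{Vi} surveys
continuity of exponents. For the analogous exchange of limits for the asymptotic
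variance of a noisy map, see \cite{CIN}.

Our method shares its picture of escape by noise with the study of stationary measures in dimension one.
Shen \cite{Sh} proved strong stochastic stability for a large class of interval
maps with critical points, and Shen and van Strien \cite{SvS} proved it for
circle maps with neutral fixed points under additive noise. In \cite{SvS} an
orbit can be trapped where there is no expansion, and it is the noise that
releases it. Here the trapped object is a tangent direction. The new difficulty
is that the noise does not act on directions, so that some traps cannot be left
at all. We have to identify these and show that they are harmless.

\section{Outline of the proof and preliminary definitions}

The inequality $\limsup\lambda_1^\eps\le\lambda_1^0$ is elementary, and the
problem is the lower bound. If there is an invariant cone field, it survives the
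noise and gives this bound, but we assume no such structure. One can also pass to
the limit in stationary measures on the projective bundle, as in \cite{FK}. The
limit measure may then charge the slow Oseledets space, and excluding this is the
whole problem.

We follow instead a scheme resembling that of \cite[Sections 3 and 4]{SvS}, which has two
parts. Outside a trap, whose size is a power of $\eps$, a random orbit inherits
the expansion of the deterministic system. To show that the trap is left, one
freezes most of the noise and integrates over the remaining variables, using
their absolute continuity. In our scheme the slow Oseledets space takes the
place of the neutral fixed point. Escaping costs a fixed power of $\eps$, and we
recover this loss from the expansion during a large multiple of $\log(1/\eps)$
steps. A comparison of this kind between polynomial losses and logarithmic times
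also underlies \cite{LY91}.

To move a direction using additive noise, we vary a finite piece of the orbit
while keeping its end point fixed. The future does not change, but the product
along the piece does. The derivatives of this product determine which directions
can escape.

\subsection{The slow space}
Write $\lambda(x)=\lambda_1(x)$. By Oseledets' theorem there is, almost
everywhere, a measurable invariant splitting $\R^k=E(x)\oplus F(x)$. Here
$E(x)\neq0$ is the Oseledets space of $\lambda(x)$, and $F(x)$ is the sum of the
other Oseledets spaces, possibly zero. Decomposing a vector along this splitting
gives the following. For a.e.\ $x$ and every $\gamma>0$,
\begin{equation}\label{eq:osel}
\frac1n\log|A^n(x)w|\to\lambda(x)
\quad\text{and}\quad
d\Big(\frac{A^n(x)w}{|A^n(x)w|},\,E(f^nx)\Big)\to0,
\end{equation}
uniformly over unit vectors $w$ with $d(w,F(x))\ge\gamma$.

The splitting is only measurable, so we shall need the following consequence of
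Lusin's theorem.

\begin{lemma}\label{lem:lusin}
Let $a_\eps,b_\eps$ be random points of $\T^d$, both with law $\Leb$, such that
$d(a_\eps,b_\eps)\to0$ in probability. Then $\lambda(a_\eps)-\lambda(b_\eps)$ and
$d(F(a_\eps),F(b_\eps))$ tend to zero in probability.
\end{lemma}

\begin{proof}
There are compact sets of measure arbitrarily close to one on which $\lambda$
and $F$ are uniformly continuous.
\end{proof}

\begin{lemma}\label{lem:basic}
For each $\eps>0$ the chain $(y_n)$ is exponentially mixing in $L^2$. In
particular its exponents are almost surely constant. Moreover,
$\limsup_{\eps\to0}\lambda_1^\eps\le\lambda_1^0$.
\end{lemma}

\begin{proof}
The transition operator is a convolution followed by composition with $f$. On
functions of mean zero its norm is
$\sup_{m\in\Z^d\setminus0}|\widehat\theta(\eps m)|$, which is less than one
because $\theta$ is absolutely continuous. By subadditivity,
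$\lambda_1^\eps\le\frac1n\EE\log\|A^n_\eps\|$ for every $n$. The right-hand side
tends to $\frac1n\int\log\|A^n\|$ as $\eps\to0$, and the infimum of these limits
over $n$ is $\lambda_1^0$.
\end{proof}

\subsection{The trap}
Suppose that $A$ is $C^r$, where $1\le r\le\infty$. For integers $q\ge1$ and
$1\le p\le r$, let $\cI(q,p)$ be the set of $q$-tuples
$\beta=(\beta_0,\dots,\beta_{q-1})$ of multi-indices in $\N^d$ whose total order
$|\beta|$ is at most $p$. Put
$$J_\beta(x)=\partial^{\beta_{q-1}}A(f^{q-1}x)\cdots
\partial^{\beta_1}A(fx)\,\partial^{\beta_0}A(x).$$
These are the partial derivatives at $h=0$ of the map
\begin{equation}\label{eq:product}
(h_0,\dots,h_{q-1})\mapsto A(f^{q-1}x+h_{q-1})\cdots A(x+h_0).
\end{equation}

\begin{definition}
Let
$$T_{q,p}(x)=\{v\in\R^k: J_\beta(x)v\in F(f^qx)\text{ for all }\beta\in\cI(q,p)\}.$$
The \emph{trap} at $x$ is the subspace $T(x)=\bigcap_{q,p}T_{q,p}(x)$.
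\end{definition}

Taking $\beta=0$ shows that $T(x)\subset F(x)$. Since $F$ is invariant and we can
append a zero multi-index to $\beta$, the spaces $T_{q,p}(x)$ decrease in $q$ as
well as in $p$. Hence $T_{q,p}(x)=T(x)$ when $q$ and $p\le r$ are large enough,
depending on $x$.

\begin{definition}
A non-empty compact set $\cW$ of non-zero subspaces of $\R^k$ is a \emph{free
family} if each $W\in\cW$ has the following properties:
\begin{enumerate}
\item the space $A(y)W$ does not depend on $y\in\T^d$, and belongs to $\cW$;
\item $W\cap T(x)=0$ for a.e.\ $x$.
\end{enumerate}
\end{definition}

For example, if $T=0$ almost everywhere, then $\{\R^k\}$ is a free family.

\subsection{The key estimate}
All our convergence statements will be deduced from the next result, which does
not require ergodicity.

\begin{theorem}\label{thm:key}
If $A$ has a free family, then
$\liminf_{\eps\to0}\lambda_1^\eps\ge\lambda_1^0$.
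\end{theorem}

\subsection{Organisation}
Section~\ref{sec:binding} treats directions which start away from the slow space,
and Section~\ref{sec:escape} treats the escape from a subspace. The two estimates
are combined in Section~\ref{sec:growth} to prove Theorem~\ref{thm:key}. In
Section~\ref{sec:trap} we analyse the trap. The Main Theorem and
Theorem~\ref{thm:flow} are proved in Section~\ref{sec:final}.

\subsection{Notation}
We write $d(w,S)$ for the Euclidean distance from a vector to a subspace. The
distance between two subspaces is the norm of the difference of their orthogonal
projections. Put $A_0=A(0)$. Fix $L\ge1$ such that $e^L$ bounds $\|Df\|$,
$\|A\|$, $\|A^{-1}\|$ and the Lipschitz constant of $A$. The map
$G(x,\bft)=(x_1,(t_1,t_2,\dots))$ preserves $\PP$, and $A_\eps^n$ is a cocycle
over $G$. In particular each $x_n$ has law $\Leb$.

\section{Estimates associated to binding periods}\label{sec:binding}

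Let
$$n=n(\eps)=\Big\lfloor\frac{\log(1/\eps)}{8L}\Big\rfloor.$$
A random orbit stays close to the deterministic one for $n$ steps. It does not do
so for an arbitrary multiple of $n$ steps, but the expansion persists.

\begin{prop}\label{prop:binding}
Fix an integer $m\ge1$ and $\delta>0$, and let $N=mn(\eps)$. With probability
tending to one as $\eps\to0$, every unit vector $w$ with $d(w,F(x))\ge\delta$
satisfies
$$|A_\eps^N(x,\bft)w|\ge e^{N(\lambda(x)-\delta)}.$$
\end{prop}

\begin{proof}
By Markov's inequality, $|t_j|\le\eps^{-1/2}$ for all $j<n$ with probability
$1-O(n\eps^{1/2})$. On this event the distances $d(y_j,f^jx)$, $j<n$, and
$d(x_n,f^nx)$ are at most $ne^{Ln}\eps^{1/2}$. Replacing the factors one at a
time gives
$$\|A^n_\eps(x,\bft)-A^n(x)\|\le n^2e^{2Ln}\eps^{1/2}.$$
Now $|A^n(x)w|\ge e^{-Ln}|w|$ and $e^{3Ln}\le\eps^{-3/8}$. So, with probability
tending to one,
\begin{equation}\label{eq:close}
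d(x_n,f^nx)=o(1)\quad\text{and}\quad
|A^n_\eps(x,\bft)w-A^n(x)w|\le o(1)\,|A^n(x)w|\ \text{ for all }w.
\end{equation}

Let $\alpha(x)>0$ be the least distance from a unit vector of $E(x)$ to $F(x)$.
For $0<\gamma\le\delta/(2m)$, let $\mathcal B$ be the event that
$|\lambda(x_n)-\lambda(x)|\le\gamma$ and that every unit vector $w$ with
$d(w,F(x))\ge\gamma$ satisfies
$$|A^n_\eps w|\ge e^{n(\lambda(x)-\delta/2)},\qquad
d\Big(\frac{A^n_\eps w}{|A^n_\eps w|},F(x_n)\Big)\ge\gamma.$$
By \eqref{eq:osel} and \eqref{eq:close}, the first of these two inequalities
holds with probability tending to one. For the same reason, the distance from
$A^n_\eps w/|A^n_\eps w|$ to $E(f^nx)$ tends to zero in probability, uniformly in
$w$. Lemma~\ref{lem:lusin} applies to $x_n$ and $f^nx$. Thus $F(x_n)$ is close to
$F(f^nx)$, and $\lambda(x_n)$ is close to $\lambda(f^nx)=\lambda(x)$, in
probability. It follows that
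$$\limsup_{\eps\to0}\PP(\mathcal B^c)\le\Leb\{\alpha\le2\gamma\}.$$

On $\bigcap_{i<m}G^{-in}\mathcal B$ we can apply the two inequalities $m$ times
in succession. For $w$ as in the statement, this gives
$$\log|A_\eps^Nw|\ge\sum_{i<m}n\big(\lambda(x_{in})-\delta/2\big)
\ge N\big(\lambda(x)-m\gamma-\delta/2\big)\ge N(\lambda(x)-\delta).$$
The upper limit of the probability that this fails is at most
$m\Leb\{\alpha\le2\gamma\}$. Now let $\gamma\to0$.
\end{proof}

\section{Estimates associated to the escape from a subspace}\label{sec:escape}

The subspace which a direction has to avoid depends on the future of the random
orbit, and we have no control of its regularity. The next estimate needs none.

\begin{prop}\label{prop:escape}
Fix integers $q\ge1$ and $1\le p\le r$, and a number $c>0$. There is a function
$\omega(\eps)$, tending to zero with $\eps$, with the following property. Let
$x\in\T^d$, let $v$ be a unit vector, and let $S\subset\R^k$ be a subspace which
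depends measurably on $(y_q,t_{q+1},t_{q+2},\dots)$. Then
$$\theta^\N\Big\{\max_{\beta\in\cI(q,p)}d(J_\beta(x)v,S)\ge c
\ \text{ and }\ d(A_\eps^q(x,\bft)v,S)<\eps^{p+1}\Big\}\le\omega(\eps).$$
\end{prop}

\begin{proof}
Lift $x$ and $f$ to $\R^d$ and put $z_j=(y_j-f^jx)/\eps$. Then $z_0=t_0$ and
$$z_{j+1}=t_{j+1}+\eps^{-1}\big(f(f^jx+\eps z_j)-f^{j+1}x\big).$$
So $(t_0,\dots,t_q)\mapsto(z_0,\dots,z_q)$ is a triangular, volume-preserving
bijection, and $|z_{j+1}|\le|t_{j+1}|+e^L|z_j|$.

Let $\vartheta$ be the density of $\theta$. Given $\eta>0$, choose $R$ so that
with probability at least $1-\eta$ we have $|t_j|\le R$ and $\vartheta(t_j)\le R$
for all $j\le q$. Restricted to this event, the law of $(z_0,\dots,z_q)$ has
density at most $R^{q+1}$ and is carried by $Q^{q+1}$. Here $Q\subset\R^d$ is a
ball which does not depend on $x$ or $\eps$. The variables $z_0,\dots,z_q$ are
independent of $t_{q+1},t_{q+2},\dots$.

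Freeze $z_q$ and $t_{q+1},t_{q+2},\dots$. This fixes $S$. Suppose that
$d(J_\beta(x)v,S)\ge c$ for some $\beta\in\cI(q,p)$. Choose a unit vector
$\ell\perp S$ with $|\langle\ell,J_\beta(x)v\rangle|\ge c$. For
$z=(z_0,\dots,z_{q-1})\in Q^q$, let
$$\varphi(z)=\big\langle\ell,\;
A(f^{q-1}x+\eps z_{q-1})\cdots A(x+\eps z_0)\,v\big\rangle.$$
Then $|\varphi(z)|\le d(A^q_\eps v,S)$. Taylor's formula for \eqref{eq:product}
gives $\varphi=P+o(\eps^p)$ on $Q^q$, uniformly in $x$, $v$ and $\ell$, where
$$P(z)=\sum_{\beta'\in\cI(q,p)}\eps^{|\beta'|}
\langle\ell,J_{\beta'}(x)v\rangle\,\frac{z^{\beta'}}{\beta'!}.$$
Let $\|P\|$ be the largest modulus of a coefficient of $P$. Then
$\|P\|\ge c\eps^p/p!$. Therefore
$$\{z\in Q^q:|\varphi(z)|<\eps^{p+1}\}
\subset\{z\in Q^q:|P(z)|\le\tau(\eps)\|P\|\},$$
where $\tau(\eps)\to0$ uniformly.

A non-zero polynomial vanishes on a null set, and the polynomials of degree at
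most $p$ and norm one form a compact set. So the volume of the set on the right
is at most some $s(\eps)\to0$, independently of $P$. By Fubini's theorem, the
probability in the statement is at most $\eta+R^{q+1}|Q|\,s(\eps)$. Since $\eta$
is arbitrary and the bound is uniform in $x$, $v$ and $S$, the result follows.
\end{proof}

\section{Growth over long times}\label{sec:growth}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
Let $\cW$ be a free family, and let $\nu$ be a probability measure on $\cW$ which
is invariant under the continuous map $W\mapsto A_0W$. Put
$$\Phi_{q,p}(x,W)=\min_{v\in W,\,|v|=1}\ \max_{\beta\in\cI(q,p)}
d\big(J_\beta(x)v,F(f^qx)\big).$$
This is positive exactly when $W\cap T_{q,p}(x)=0$. Fix $\eta>0$. By the
definition of a free family and Fubini's theorem, we can choose $q$, $p$ and
$c>0$ such that
\begin{equation}\label{eq:phi}
(\Leb\times\nu)\{\Phi_{q,p}<2c\}\le\eta.
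\end{equation}
Let $C_0$ bound $\|J_\beta\|$ for $\beta\in\cI(q,p)$, and let $\delta=c/C_0$.
Fix $m\ge1$, put $N=mn(\eps)$, and define
$$\psi_\eps(x,W)=\inf_{v\in W,\,|v|=1}
\int\log|A_\eps^{q+N}(x,\bft)v|\,d\theta^\N(\bft).$$

\medskip\noindent\textbf{Claim 1.}
\emph{We have $(q+N)\lambda_1^\eps\ge\int\psi_\eps\,d(\Leb\times\nu)$.}

Choose $W$ with law $\nu$, independently of $(x,\bft)$, and a unit vector
$v\in W$ depending measurably on $W$. For every $j$, the vector $A^j_\eps v$ lies
in $A_0^jW$, and the pair $(x_j,A_0^jW)$ has law $\Leb\times\nu$. Conditioning on
$x,W,t_0,\dots,t_{j-1}$ gives
$$\EE\log|A_\eps^{j+q+N}v|-\EE\log|A_\eps^jv|\ge\EE\,\psi_\eps(x_j,A_0^jW)
=\int\psi_\eps\,d(\Leb\times\nu).$$
Sum over the multiples $j$ of $q+N$, and use
$\lambda_1^\eps=\lim\frac1j\EE\log\|A_\eps^j\|$. This proves the claim.

\medskip
To estimate $\psi_\eps$, write $A_\eps^{q+N}=BA_\eps^q$, where
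$B=A(y_{q+N-1})\cdots A(y_q)$. Put $\Gamma=e^{N(\lambda(x)-2\eta)}$. Let $S$ be
the span of the eigenvectors of $B^{\mathsf T}B$ with eigenvalues less than
$\Gamma^2$. For fixed $x$, the space $S$ depends only on
$(y_q,t_{q+1},t_{q+2},\dots)$. Unit vectors $w\in S$ satisfy $|Bw|<\Gamma$, and
\begin{equation}\label{eq:B}
|Bw|\ge\Gamma\,d(w,S)\quad\text{for all }w\in\R^k.
\end{equation}
Let $\mathcal G$ be the event that every unit vector of $S$ is within distance
$\delta$ of $F(f^qx)$.

\medskip\noindent\textbf{Claim 2.}
\emph{We have $\PP(\mathcal G)\to1$ as $\eps\to0$.}

Apply Proposition~\ref{prop:binding} at the point $G^q(x,\bft)$, with
$\min(\delta/2,\eta)$ in place of $\delta$, and apply Lemma~\ref{lem:lusin} to
$x_q$ and $f^qx$. With probability tending to one, the following three statements
hold:
\begin{itemize}
\item $|Bw|\ge e^{N(\lambda(x_q)-\eta)}$ for all unit $w$ with
$d(w,F(x_q))\ge\delta/2$;
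\item $\lambda(x_q)\ge\lambda(x)-\eta$;
\item $d(F(x_q),F(f^qx))\le\delta/2$.
\end{itemize}
By the first two, unit vectors of $S$ are within $\delta/2$ of $F(x_q)$. The
third then gives $\mathcal G$, which proves the claim.

\medskip
On $\mathcal G$, projecting $w$ orthogonally to $S$ shows that
$$d(w,F(f^qx))\le d(w,S)+\delta|w|\quad\text{for all }w.$$
Suppose that $\Phi_{q,p}(x,W)\ge2c$, and let $v\in W$ be a unit vector. On
$\mathcal G$ we then have
$$\max_{\beta\in\cI(q,p)}d(J_\beta(x)v,S)\ge2c-C_0\delta=c.$$
Let $g_\eps(x)=\theta^\N\{\bft:(x,\bft)\notin\mathcal G\}$. By
Proposition~\ref{prop:escape} and \eqref{eq:B},
$$|A_\eps^{q+N}(x,\bft)v|\ge\eps^{p+1}\Gamma$$
outside a set of $\bft$ of measure at most $g_\eps(x)+\omega(\eps)$. In all cases
$|A_\eps^{q+N}v|\ge e^{-L(q+N)}$ and $\Gamma\le e^{LN}$. Hence, for every $W$ and
a.e.\ $x$,
\begin{multline*}
\psi_\eps(x,W)\ge N(\lambda(x)-2\eta)-(p+1)\log(1/\eps)\\
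-2L(q+N)\big(\mathbf 1_{\{\Phi_{q,p}<2c\}}(x,W)+g_\eps(x)+\omega(\eps)\big).
\end{multline*}
Integrate this inequality, and use \eqref{eq:phi} and the two claims. Since
$\log(1/\eps)/N\to8L/m$, we obtain
$$\liminf_{\eps\to0}\lambda_1^\eps
\ge\lambda_1^0-2\eta-\frac{8L(p+1)}{m}-2L\eta.$$
The integer $p$ was chosen before $m$. Let $m\to\infty$, and then $\eta\to0$.
\end{proof}

\section{The structure of the trap}\label{sec:trap}

\subsection{Smooth cocycles}
In this subsection $r=\infty$. We show that the derivatives of the cocycle along
almost every orbit generate one and the same algebra. The construction is
analogous to that of a holonomy algebra from the curvature and its derivatives,
see \cite[Chapter II]{KN}.

\begin{prop}\label{prop:algebra}
Let $A$ be $C^\infty$. Assume that $f$ is totally ergodic or that $A$ is real
analytic. Then there is an algebra $\fA$ of $k\times k$ matrices, containing the
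identity, such that:
\begin{enumerate}
\item $A_0^{-1}\fA A_0=\fA$, and $A_0^{-1}A(y)\in\fA$ for all $y\in\T^d$;
\item for a.e.\ $x$ and all $v\in T(x)$, we have $\fA v\subset F(x)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\fL_q(x)$ be the linear span of the matrices $J_\beta(x)$, where $\beta$
runs over all $q$-tuples of multi-indices. It contains the invertible matrix
$A^q(x)$, and
\begin{equation}\label{eq:mult}
\fL_{q+q'}(x)=\operatorname{span}\big(\fL_{q'}(f^qx)\,\fL_q(x)\big).
\end{equation}
Let $D$ be the maximum of $\dim\fL_q(x)$ over all $q$ and $x$. Put
$U_q=\{x:\dim\fL_q(x)=D\}$ and $U=\bigcup_qU_q$. Each $U_q$ is open. By
\eqref{eq:mult}, $U_q\cup f^{-1}U_q\subset U_{q+1}$.

The space $\fL_q$ is locally constant on $U_q$. Indeed, near a point of $U_q$ it
has a basis $M_1,\dots,M_D$ chosen among the $C^1$ functions $J_\beta$. By the
chain rule, the partial derivatives of each $M_i$ at $x$ lie in $\fL_q(x)$. So
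the derivatives of $M_1\wedge\dots\wedge M_D$ are multiples of it, and its
direction is locally constant.

\medskip\noindent\emph{Step 1. The set $U$ is connected and has full measure.}
If $A$ is analytic, then $\fL_1(x)$ is the span of all the values of $A$. So
$\fL_q(x)$ does not depend on $x$, and $U=\T^d$. Suppose that $f$ is totally
ergodic, and let $V$ be a component of $U$. By Poincar\'e recurrence, $f^{-j}V$
meets $V$ for some $j\ge1$. It is a connected subset of $U$, so
$f^{-j}V\subset V$. Since $f^j$ is ergodic, $V$ has full measure. Any other
component would have positive measure, so $V=U$.

\medskip\noindent\emph{Step 2. Construction of the algebra.}
For $x\in U_q$, let $\fa(x)=A^q(x)^{-1}\fL_q(x)$. By \eqref{eq:mult} and the
maximality of $D$, this space does not depend on $q$, and
\begin{equation}\label{eq:conj}
\fa(x)=A(x)^{-1}\fa(fx)A(x)\quad\text{whenever }x,fx\in U.
\end{equation}
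Let $U'=\bigcap_{j\ge0}f^{-j}U$, a set of full measure. For $x\in U'\cap U_q$,
\eqref{eq:mult} and \eqref{eq:conj} give
$$\fa(x)\supset A^q(x)^{-1}\fa(f^qx)\,\fL_q(x)
=\big(A^q(x)^{-1}\fa(f^qx)A^q(x)\big)\,\fa(x)=\fa(x)\,\fa(x).$$
Thus $\fa(x)$ is an algebra containing the identity. By the Cayley--Hamilton
theorem it contains the inverse of each of its invertible elements.

Take a ball in $U_q$ on which $\fL_q$ is constant, and a point $x\in U'$ in this
ball. For any $x'$ in the ball, the matrix $b=A^q(x)^{-1}A^q(x')$ lies in
$\fa(x)$. Hence $\fa(x')=b^{-1}\fa(x)=\fa(x)$. So $\fa$ is locally constant on
$U$, and by Step 1 it is equal to a fixed algebra $\fA$.

\medskip\noindent\emph{Step 3. Conclusion.}
For $x\in U$, \eqref{eq:mult} gives $A(x)^{-1}\fL_1(x)\subset\fA$. Together with
\eqref{eq:conj}, this shows that
$$A(x)^{-1}\partial_iA(x)\in\fA,\qquad A(x)^{-1}\fA A(x)=\fA$$
on a dense set, and therefore everywhere. Along a smooth path $y(s)$ starting at
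$0$, the matrix $b(s)=A_0^{-1}A(y(s))$ solves an equation $b'=bX(s)$ with
$X(s)\in\fA$ and $b(0)=I$. Hence $b(s)\in\fA$, which proves (1). For a.e.\
$x\in U_q$ and all $v\in T(x)$, we have
$\fL_q(x)v\subset F(f^qx)=A^q(x)F(x)$. This proves (2).
\end{proof}

The next proof uses the maximal dimension argument of Furstenberg \cite{Fu}.

\begin{prop}\label{prop:free}
Let $f$ be totally ergodic and let $A$ be $C^\infty$. Suppose that the matrices
$A(y)$ have no common invariant subspace other than $0$ and $\R^k$. Then $A$ has
a free family.
\end{prop}

\begin{proof}
Call a subspace a \emph{module} if it is invariant under $\fA$. By
Proposition~\ref{prop:algebra}(1), for every module $W$ we have $A(y)W=A_0W$ for
all $y$, and $A_0W$ is again a module. Put $Z(W)=\{x:W\subset F(x)\}$. Up to null
sets,
$$f(Z(W))=Z(A_0W),\qquad Z(W)\cap Z(W')=Z(W+W').$$

We claim that $Z(W)$ is null for every non-zero module $W$. If not, choose a
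module $V\ne0$ of maximal dimension with $\Leb Z(V)>0$. Note that $V\neq\R^k$,
because $F(x)\ne\R^k$. By recurrence, $Z(V)\cap Z(A_0^jV)$ has positive measure
for some $j\ge1$. Maximality gives $A_0^jV=V$. So $Z(V)$ is invariant under
$f^j$, and has full measure. Then $Z(V+A_0V)$ has full measure as well, and
$A_0V=V$. Thus $V$ is invariant under every $A(y)$, which is a contradiction.

Let $\cW$ be the set of non-zero modules of minimal dimension. It is compact and
invariant under $A_0$. Let $W\in\cW$. By minimality, $\fA v=W$ for every non-zero
$v\in W$. By Proposition~\ref{prop:algebra}(2), almost every $x$ with
$W\cap T(x)\ne0$ therefore lies in the null set $Z(W)$.
\end{proof}

\subsection{Area-preserving maps}
Now let $d=2$, let $f$ be $C^2$, and take $A=Df$ and $r=1$. On the set
$H=\{\lambda>0\}$, the space $F(x)$ is the stable direction. Outside $H$ it is
zero. Put
$$W^s(x)=\Big\{y:\limsup_{j\to\infty}\tfrac1j\log d(f^jx,f^jy)<0\Big\}.$$
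Two such sets are equal or disjoint, and $f(W^s(x))=W^s(fx)$. We use two standard
facts from Pesin theory.

\begin{enumerate}
\item[(P1)] For a.e.\ $x\in H$, the set $W^s(x)$ is an injectively immersed
$C^2$ copy of $\R$, tangent at $x$ to $F(x)$. Its unsigned curvature $\kappa(x)$
at $x$ is measurable. There is a measurable function $\rho>0$ such that $W^s(x)$
extends for length at least $\rho(x)$ on both sides of $x$. See \cite{Pe,PS}.
\item[(P2)] If $Y\subset H$ is measurable and invariant up to a null set, then
for a.e.\ $x\in Y$, almost every point of $W^s(x)$ with respect to arc length
lies in $Y$. This is the absolute continuity of the conditional measures on
stable curves, together with the positivity of their densities. See \cite{Pe}
and \cite[Section 6]{LY85}.
\end{enumerate}

\begin{prop}\label{prop:rigid}
Either $T(x)=0$ for a.e.\ $x$, or there are a vector $e\neq0$ and a number $\mu$
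with $0<|\mu|<1$ such that $Df(y)e=\mu e$ for every $y\in\T^2$.
\end{prop}

\begin{proof}
Suppose that $T(x)\ne0$. Then $x\in H$ and $T(x)=F(x)$. Let $y=f^jx$ with
$j\ge0$, and let $e$ be a unit vector in $F(y)$. Use the tuples $\beta$ of length
$j+1$ which have a single derivative, in the last place. They give
$D^2f(y)(w,e)\in Df(y)F(y)$ for all $w$. By the symmetry of $D^2f$, the linear
map
$$X=Df(y)^{-1}D^2f(y)(e,\cdot)$$
takes its values in $\R e$. Therefore $Xe=(\tr X)e$. But
$\tr X=\partial_e\log|\det Df|(y)=0$, so
\begin{equation}\label{eq:affine}
D^2f(y)(e,e)=0.
\end{equation}

Let $Y_0\subset H$ be the set of points whose whole forward orbit satisfies
\eqref{eq:affine}. It is invariant up to a null set. If the first alternative
fails, it has positive measure. Since $|\det Df|=1$, \eqref{eq:affine} and the
formula for the curvature of an image curve give
$$\kappa(f^jx)=\kappa(x)\,\|Df^j(x)|_{F(x)}\|^{-3}\quad\text{for a.e.\ }x\in Y_0.$$
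The last factor tends to infinity. By Poincar\'e recurrence, $\kappa=0$ almost
everywhere on $Y_0$.

Apply (P2) to the set $Y$ of points of $Y_0$ at which (P1) holds and $\kappa=0$.
We can choose $x\in Y$ with $\limsup_j\rho(f^jx)>0$ such that, for every
$j\ge0$, almost every point of $W^s(f^jx)$ lies in $Y$. By continuity, the curve
$W^s(f^jx)$ has zero curvature everywhere, and \eqref{eq:affine} holds all along
it, with $e$ its tangent vector. So each of these curves is straight, and $f$ is
affine on it.

In particular $f^j$ multiplies all lengths on $W^s(x)$ by
$\|Df^j(x)|_{F(x)}\|$, which tends to zero. Since $\limsup_j\rho(f^jx)>0$, the
curve $W^s(x)$ is a complete line $x+\R e$. It is injectively immersed, so its
slope is irrational and it is dense. The vector $e'=Df(y)e$ is constant along
this line, hence on all of $\T^2$. Also $W^s(fx)=fx+\R e'$. If $e'$ were not
parallel to $e$, the lines $W^s(x)$ and $W^s(fx)$ would meet without being equal.
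So $e'=\mu e$, and $|\mu|<1$ because $e\in F(x)$.
\end{proof}

\section{Stochastic stability}\label{sec:final}

\subsection{Proof of the Main Theorem}
By Lemma~\ref{lem:basic} and Theorem~\ref{thm:key}, a cocycle with a free family
satisfies $\lambda_1^\eps\to\lambda_1^0$.

\medskip\noindent\emph{Statement (1).}
Since $\lambda_2^\eps=-\lambda_1^\eps$ for all $\eps\ge0$, it is enough to treat
the top exponent. In the first case of Proposition~\ref{prop:rigid}, $\{\R^2\}$
is a free family. In the second case, all the matrices $Df(y)$ are triangular in
a fixed basis, with diagonal entries $\mu$ and $\pm1/\mu$. Then
$\lambda_1^\eps=-\log|\mu|$ for every $\eps\ge0$.

\medskip\noindent\emph{Statement (2).}
The sum $\lambda_1^\eps+\dots+\lambda_i^\eps$ is the top exponent of the $i$-th
exterior power of $A$. So it suffices to show that
$\lambda_1^\eps\to\lambda_1^0$ for every $C^\infty$ cocycle. We use induction on
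$k$. If the matrices $A(y)$ have no proper non-zero invariant subspace in common,
in particular if $k=1$, then Proposition~\ref{prop:free} applies.

Otherwise let $V$ be such a subspace, and let $A'$ and $A''$ be the cocycles
induced on $V$ and on $\R^k/V$. Clearly
$$\lambda_1^\eps(A)\ge\max\big(\lambda_1^\eps(A'),\lambda_1^\eps(A'')\big).$$
For $\eps=0$ this is an equality. Indeed, if $E(x)\cap V\ne0$ on a set of
positive measure, then $\lambda_1^0(A')=\lambda_1^0(A)$ by ergodicity. If not,
then by recurrence the angle between $E(f^jx)$ and $V$ does not tend to zero, and
so $\lambda_1^0(A'')=\lambda_1^0(A)$. The induction hypothesis now gives
$\liminf\lambda_1^\eps(A)\ge\lambda_1^0(A)$, and Lemma~\ref{lem:basic} gives the
opposite bound.

\medskip\noindent\emph{Statement (3).}
Suppose that $f^p$ is not ergodic. Choose $a\in C^\infty(\T^d)$ with mean zero
whose Birkhoff average $\bar a$ under $f^p$ is not almost everywhere zero. On the
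space with basis $e_*$ and $e_j$, $j\in\Z/p\Z$, define
$$A(x)e_*=e_*,\qquad A(x)e_0=e^{a(x)}e_1,\qquad A(x)e_j=e_{j+1}\quad(j\ne0).$$
The vectors $e_0$ and $e_*$ show that $\lambda_1(x)\ge\max(\bar a(x)/p,0)$. Since
$\bar a$ has mean zero, $\lambda_1^0>0$. On the other hand, $A_\eps^{lp}$ is
diagonal, with entries $1$ and
$$\exp\sum_{i<l}a(y_{j+ip}),\qquad 0\le j<p.$$
By the mixing in Lemma~\ref{lem:basic}, these sums are almost surely $o(l)$. So
$\lambda_1^\eps=0$.

\medskip\noindent\emph{Statement (4).}
The algebra $\fA$ of Proposition~\ref{prop:algebra} contains all the matrices
$A(x)^{-1}A(y)$. Hence $\fA v=\R^k$ for every $v\neq0$. As $F(x)\ne\R^k$, the
trap is zero almost everywhere, and $\{\R^k\}$ is a free family. \qed

\begin{rema}\label{rem:four}
Katok \cite{Ka} constructed a $C^\infty$ area-preserving diffeomorphism of a disc
which has non-zero exponents almost everywhere and is infinitely tangent to the
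identity at the boundary. Extend it by the identity to a diffeomorphism $g$ of
$\T^2$. Its top exponent $\lambda_g$ is not almost everywhere constant. Let
$f=g\times g$ on $\T^4$. Then $\lambda_1^\eps(Df)$ is the larger of the top
exponents of the two noisy factors, so it tends to $\int\lambda_g$ by statement
(1). However,
$$\lambda_1^0(Df)=\iint\max(\lambda_g(x),\lambda_g(y))\,dx\,dy>\int\lambda_g.$$
Taking a product with the identity gives examples for every $d\ge4$.
\end{rema}

\subsection{Proof of Theorem~\ref{thm:flow}}
Let $\phi_s$ be the flow of $u$ from time $0$ to time $s$, so that $f=\phi_1$.
For a path $\xi$ in $\T^2$, let $M_s(\xi)$ solve
$\dot M_s=Du(s,\xi_s)M_s$ with $M_0=I$. The stochastic flow preserves area, and
its derivative at time $s$ is $M_s(X)$. We use the notation of the previous
sections with $A=Df$, $r=1$, $x_j=X_j$ and $A_\eps^j=M_j(X)$. The variable $t_j$
is now the Brownian increment path on $[j,j+1]$, and $L$ also bounds $\|Du\|$ and
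$\|D^2u\|$. The top exponent is $\lim\frac1j\EE\log\|A_\eps^j\|$, the other is its
negative, and the upper bound in Lemma~\ref{lem:basic} holds as before.

Since $f$ is isotopic to the identity, $\int Df=I$. So the second alternative of
Proposition~\ref{prop:rigid} is impossible, and $T=0$ almost everywhere.
Gronwall's inequality gives \eqref{eq:close} on the event
$\sup_{s\le n}|W_s|\le\eps^{-1/2}$. Hence Proposition~\ref{prop:binding} holds,
with the same proof. Section~\ref{sec:growth} then applies with $\cW=\{\R^2\}$
and with $B$ the derivative of the stochastic flow from time $q$ to time $q+N$,
provided that Proposition~\ref{prop:escape} holds for $p=1$. In that proposition
$S$ now depends on $X_q$ and on the increments of $W$ after time $q$. We finish
by proving this version.

Put $z_s=(X_s-\phi_s(x))/\eps$ for $0\le s\le q$, using lifts. Then
$dz=b\,ds+dW$ with $|b|\le L|z|$. So $\sup|z|\le R$ with probability close to one
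if $R$ is large, uniformly in $x$ and $\eps$. On this event the drift is bounded
by $LR$. By Girsanov's theorem, the law of $z$ restricted to the event has a
density with respect to Wiener measure whose $L^2$ norm is bounded in terms of
$L$, $R$ and $q$. By the Cauchy--Schwarz inequality, it suffices to prove the
estimate when $z$ is a Brownian motion and $\sup|z|\le R$.

Condition on $z_q$ and on the later increments. This fixes $S$, and $z$ becomes a
Brownian bridge. Choose a unit vector $\ell\perp S$ and $\beta\in\cI(q,1)$ with
$|\langle\ell,J_\beta(x)v\rangle|\ge c$. By variation of constants,
$$\varphi(z):=\langle\ell,M_q(X)v\rangle
=\langle\ell,Df^q(x)v\rangle+\eps\int_0^qh(s)\cdot z_s\,ds+O(\eps^2),$$
where
$$h_i(s)=\big\langle\ell,\;Df^q(x)\,D\phi_s(x)^{-1}\,
\partial_iDu(s,\phi_s(x))\,D\phi_s(x)\,v\big\rangle.$$
If $\beta=0$, then $|\varphi|\ge c/2$ for small $\eps$, and we are done.
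Otherwise $\beta$ consists of one derivative $\partial_i$ in some place $j$. If
$e_i$ denotes the $i$-th coordinate vector, then
$$\langle\ell,J_\beta(x)v\rangle
=\int_j^{j+1}h(s)\cdot D\phi_{s-j}(f^jx)\,e_i\,ds.$$
Hence $\sup|h|\ge ce^{-L}$.

As $x$, $v$ and $\ell$ vary, the functions $h$ form a compact subset of
$C([0,q],\R^2)$. The variance of the Gaussian variable $\int h\cdot z\,ds$ depends
continuously on $h$, does not depend on $z_q$, and is positive for $h\neq0$. So it
is bounded away from zero. The inequality $|\varphi|<\eps^2$ confines this
variable to an interval of length $O(\eps)$, and therefore has conditional
probability $O(\eps)$. Since $|\varphi|\le d(A_\eps^qv,S)$, the proof is complete.
\qed

\begin{thebibliography}{LY91}

\bibitem[BXY]{BXY} A.~Blumenthal, J.~Xue and L.-S.~Young, \emph{Lyapunov
exponents for random perturbations of some area-preserving maps including the
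standard map}, Ann. of Math. \textbf{185} (2017), 285--310.

\bibitem[Bo]{Bo} J.~Bochi, \emph{Genericity of zero Lyapunov exponents}, Ergodic
Theory Dynam. Systems \textbf{22} (2002), 1667--1696.

\bibitem[CDK]{CDK} A.~Cai, P.~Duarte and S.~Klein, \emph{Mixed
random-quasiperiodic cocycles}, Bull. Braz. Math. Soc. \textbf{53} (2022).

\bibitem[CIN]{CIN} W.~Cooperman, G.~Iyer and J.~Nolen, \emph{Residual diffusivity
for expanding Bernoulli maps}, arXiv:2505.19378.

\bibitem[FGQ]{FGQ} G.~Froyland, C.~Gonz\'alez-Tokman and A.~Quas,
\emph{Stochastic stability of Lyapunov exponents and Oseledets splittings for
semi-invertible matrix cocycles}, Comm. Pure Appl. Math. \textbf{68} (2015),
2052--2081.

\bibitem[Fu]{Fu} H.~Furstenberg, \emph{Noncommuting random products}, Trans.
Amer. Math. Soc. \textbf{108} (1963), 377--428.

\bibitem[FK]{FK} H.~Furstenberg and Y.~Kifer, \emph{Random matrix products and
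measures on projective spaces}, Israel J. Math. \textbf{46} (1983), 12--32.

\bibitem[Ka]{Ka} A.~Katok, \emph{Bernoulli diffeomorphisms on surfaces}, Ann. of
Math. \textbf{110} (1979), 529--547.

\bibitem[Ki]{Ki} Y.~Kifer, \emph{Perturbations of random matrix products},
Z. Wahrsch. Verw. Gebiete \textbf{61} (1982), 83--95.

\bibitem[KN]{KN} S.~Kobayashi and K.~Nomizu, \emph{Foundations of differential
geometry I}, Interscience, 1963.

\bibitem[LY85]{LY85} F.~Ledrappier and L.-S.~Young, \emph{The metric entropy of
diffeomorphisms I}, Ann. of Math. \textbf{122} (1985), 509--539.

\bibitem[LY91]{LY91} F.~Ledrappier and L.-S.~Young, \emph{Stability of Lyapunov
exponents}, Ergodic Theory Dynam. Systems \textbf{11} (1991), 469--484.

\bibitem[Pe]{Pe} Ya.~B.~Pesin, \emph{Characteristic Lyapunov exponents and smooth
ergodic theory}, Russian Math. Surveys \textbf{32} (1977), no.~4, 55--114.

\bibitem[PS]{PS} C.~Pugh and M.~Shub, \emph{Ergodic attractors}, Trans. Amer.
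Math. Soc. \textbf{312} (1989), 1--54.

\bibitem[Sh]{Sh} W.~Shen, \emph{On stochastic stability of non-uniformly
expanding interval maps}, Proc. Lond. Math. Soc. \textbf{107} (2013), 1091--1134.

\bibitem[SvS]{SvS} W.~Shen and S.~van Strien, \emph{On stochastic stability of
expanding circle maps with neutral fixed points}, Dyn. Syst. \textbf{28} (2013),
423--452.

\bibitem[Vi]{Vi} M.~Viana, \emph{Lectures on Lyapunov exponents}, Cambridge
University Press, 2014.

\bibitem[Yo]{Yo} L.-S.~Young, \emph{Random perturbations of matrix cocycles},
Ergodic Theory Dynam. Systems \textbf{6} (1986), 627--637.

\end{thebibliography}

\end{document}
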